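\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\rvol}{\mathrm{Vol}_{\mathbb{R}}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\ediv}{\mathrm{div}_{\mathbb{R}}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dist}{\mathrm{dist}}

\title{Sharp nonlinear isoperimetric inequalities for minimal submanifolds in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Min and Seo proved that the Euclidean volume of a complete proper minimal
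$k$-submanifold of the Poincar\'e ball is at most $1/k$ times that of its ideal
boundary. Whenever the ideal boundary has smaller volume than $\mathbb S^{k-1}$,
we replace this by the best possible bound: in every dimension and codimension,
totally geodesic caps are the only submanifolds of largest volume with given
boundary volume. For surfaces the inequality reads $A\le L^2/(2\pi+L)$. It follows
from a new monotonicity theorem. The same method shows that compact minimal
submanifolds of $\Hy^n$ of codimension at most four satisfy the sharp
isoperimetric inequality of $\Hy^k$, with no assumption on their topology or on
their boundary.
\end{abstract}

\section{Introduction}

Write $\omega_k$ for the volume of the unit ball $B^k\subset\R^k$. It is a
long-standing conjecture that the isoperimetric inequality
\begin{equation}\label{eq:classical}
k^k\omega_k\vol(\Omega)^{k-1}\le\vol(\partial\Omega)^k
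\end{equation}
passes from domains in $\R^k$ to all compact $k$-dimensional minimal submanifolds
$\Omega$ of $\R^n$. Carleman \cite{Carleman} treated minimal disks, and Almgren
\cite{Almgren} treated area minimizers. Brendle \cite{B1} proved the conjecture in
codimension at most two by the Alexandrov--Bakelman--Pucci (ABP) method, and Han
and Xu \cite{HX} recently reached codimension four.

Less is known in the hyperbolic space $\Hy^n$ of curvature $-1$. Choe and Gulliver
\cite{CG1} proved
\begin{equation}\label{eq:CG}
4\pi\,\mathrm{Area}(\Omega)+\mathrm{Area}(\Omega)^2\le\mathrm{Length}(\partial\Omega)^2
\end{equation}
for minimal surfaces with radially connected boundary. In all dimensions one has
the linear inequality $(k-1)\vol(\Omega)\le\vol(\partial\Omega)$ of \cite{Yau,CG2}
and, for $k\geq3$, the sharp $L^2$-Sobolev inequality of Case and Mengesha
\cite{CM}. The recent comparison theorems \cite{O1,O2} in nonpositive curvature
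concern domains in simply connected manifolds and fillings of cycles. They do not
cover general minimal submanifolds.

Min and Seo \cite{MS} considered complete proper minimal submanifolds $\Sigma^k$ of
the Poincar\'e ball $B^n$ and measured them with the Euclidean metric. Their main
theorem is
\begin{equation}\label{eq:MS}
\rvol(\Sigma)\le\frac1k\,\rvol(\partial_\infty\Sigma).
\end{equation}
They deduced the analogue of \eqref{eq:classical} when
$\rvol(\partial_\infty\Sigma)\ge k\omega_k$. They also observed that this analogue
fails for the \emph{caps}, that is, the complete totally geodesic $k$-planes,
unless they pass through the origin $O$. In this paper we find the optimal
inequality in the remaining range $\rvol(\partial_\infty\Sigma)<k\omega_k$.

Throughout, $2\le k<n$. Submanifolds are smooth, immersed and nonempty, they may be
disconnected, and volumes are counted with multiplicity. With $B_R$ the Euclidean
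ball of radius $R$ about $O$, we put
\[
\rvol(\partial_\infty\Sigma)=\liminf_{R\to1}\rvol(\Sigma\cap\partial B_R),
\]
where $R$ runs over the radii for which the intersection is transversal. We always
assume that this number is finite. It is the limit used in the proof of
\eqref{eq:MS}, and it is the volume of the ideal boundary when $\overline\Sigma$ is
a $C^1$ manifold with boundary transversal to $\partial B^n$. For $a>0$ let
\[
c_k(a)=\int_a^\infty\frac{(s^2-a^2)^{(k-2)/2}}{(1+s)^k}\,ds .
\]
This function is strictly decreasing, with $c_k(1)=1/k$ and $c_k(a)\to0$ as
$a\to\infty$. Our main result is the following.

\begin{theorem*}
Suppose that $\Sigma^k\subset B^n$ is complete, proper and minimal, and define $a$
by $\rvol(\partial_\infty\Sigma)=k\omega_k\,a^{1-k}$. Then
\[
\rvol(\Sigma)\le c_k(a)\,\rvol(\partial_\infty\Sigma),
\]
and the caps are the only cases of equality.
\end{theorem*}

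\noindent This is strictly stronger than \eqref{eq:MS} exactly when
$\rvol(\partial_\infty\Sigma)<k\omega_k$, and it is attained for every boundary
volume in that range. It also gives the best constant in an inequality of the form
\eqref{eq:classical} valid for all $\Sigma$ (Corollary \ref{cor:power}).

In Section 2, we set up the ABP method in the upper half-space model. The method is
due to Cabr\'e \cite{Cabre} for domains and to Brendle \cite{B1} for submanifolds;
see \cite{CRS} for weighted versions. The new observation is that, for a
hyperbolic minimal submanifold, the Euclidean mean curvature enters the Jacobian
estimate only through the vertical component of the slope.

In Section 3, we prove the monotonicity theorem behind the main result. Let $\rho$
denote hyperbolic distance from the origin.

\begin{theorem*}
For $\Sigma$ as above and $\lambda>0$, define $a(\lambda)$ by
\[
\int_\Sigma e^{-\lambda\cosh\rho}\,dV=\int_{\Hy^k}e^{-\lambda a(\lambda)\cosh\rho}\,dV .
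\]
Then $a(\lambda)$ is nondecreasing, and it is constant only for caps.
\end{theorem*}

\noindent The monotonicity formulas of \cite{Anderson,MS,Nguyen,NZ2} come from the
divergence theorem alone. This one comes from a logarithmic Sobolev type
inequality. As in Brendle's Euclidean inequality \cite{B2}, a Gaussian target
measure removes the dependence on the codimension. The main theorem is deduced in
Section 4.

In Section 5, we turn to the hyperbolic volume. Let $I(V)$ be the boundary volume
of a geodesic ball of volume $V$ in $\Hy^k$, and let $H$ be the trace of the second
fundamental form.

\begin{theorem*}
If $\Omega^k\subset\Hy^n$ is compact and $n\le k+4$, then
\[
\vol(\partial\Omega)+\int_\Omega|H|\,dV\ge I(\vol(\Omega)),
\]
with equality precisely for geodesic balls in totally geodesic $k$-planes.
\end{theorem*}

\noindent In particular, \eqref{eq:CG} holds for every compact minimal surface in
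$\Hy^n$, $n\le6$. To our knowledge the sharp inequality for general minimal
submanifolds was not known even for surfaces in $\Hy^3$. The proof uses a first
moment of the target measure, in the spirit of \cite{CNV}. The range $n\le k+4$ is
that of Han and Xu \cite{HX} in Euclidean space. Here the two codimensions beyond
Brendle's range are gained by Lemma \ref{lem:convex}, and we claim no priority for
that step.

\section{Contact sets in the upper half-space}

In this section $\Hy^n=\{x\in\R^n: y:=x_n>0\}$ carries the metric
$y^{-2}|dx|^2$, and $e=(0,\dots,0,1)$. Let $\Omega$ be a compact connected
$k$-dimensional submanifold with smooth, possibly empty, boundary. The hyperbolic
volume forms of $\Omega$ and $\partial\Omega$ are $dV$ and $d\sigma$. The Euclidean
ones are $y^kdV$ and $y^{k-1}d\sigma$.

We write $D$, $\ediv$, $\bar\nu$ and $\bar A$ for the gradient, divergence, outer
unit conormal and second fundamental form induced by the Euclidean metric. The
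normal space at $x$ is $N_x$, and $e^\perp$ is the normal part of $e$. The
hyperbolic second fundamental form is
\begin{equation}\label{eq:A}
A(X,Y)=\bar A(X,Y)+y^{-1}\langle X,Y\rangle\,e^\perp .
\end{equation}
Thus $\tr\bar A+ky^{-1}e^\perp$ has Euclidean length $|H|/y$, where $|H|$ is the
hyperbolic length of the hyperbolic mean curvature vector. For $v\in C^2(\Omega)$,
$x\in\Omega$ and $\eta\in N_x$, put
\begin{gather*}
Lv=y^{k+1}\ediv(y^{-k}Dv)=y\,\tr D^2v-k\langle Dv,e\rangle,\\
\xi=Dv(x)+\eta,\qquad M=D^2v(x)-\langle\bar A,\eta\rangle .
\end{gather*}

\begin{lem}\label{lem:abp}
Assume that $\partial v/\partial\bar\nu=R>0$ on $\partial\Omega$. There is a Borel
family of convex, possibly empty, sets $C_x\subset N_x$ with the following
properties.
\begin{enumerate}
\item[(i)] If $\eta\in C_x$, then $M\ge0$ and $y\,\tr M\le Lv+k\xi_n+|H||\eta|$.
\item[(ii)] Each $\xi$ with $|\xi|<R$ arises from some $x$ and some $\eta\in C_x$.
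For every Borel function $\psi\ge0$ vanishing outside $\{|\xi|<R\}$,
\[
\int_{\R^n}\psi\,d\xi=\int_\Omega\int_{C_x}\psi(\xi)\,y^k\det M\,d\eta\,dV .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Call $\xi\in\R^n$ a slope at an interior point $x$ if $v-\langle\xi,\cdot\rangle$
attains its minimum over $\Omega$ at $x$. The slopes at $x$ form a convex subset
$Dv(x)+C_x$ of $Dv(x)+N_x$. Interior points with the same position in $\R^n$ and
the same value of $v$ have the same slopes. We keep one point from each such class,
and put $C_x=\emptyset$ at the others and on $\partial\Omega$. (For a Borel choice,
cover $\Omega$ by finitely many embedded pieces and prefer the piece of least
index.)

If $\eta\in C_x$, then $M$ is the Hessian of $v-\langle\xi,\cdot\rangle$ at a
minimum, so $M\ge0$. By \eqref{eq:A},
\[
y\,\tr M\le Lv+k\langle Dv,e\rangle+k\langle\eta,e\rangle+|H||\eta| ,
\]
which is (i).

If $|\xi|<R$, the outer conormal derivative of $v-\langle\xi,\cdot\rangle$ is
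positive, so every minimum point is interior. The minimum value is a concave
function of $\xi$. Where it is differentiable, its gradient is minus the position
of each minimum point. Hence almost every $\xi$ with $|\xi|<R$ comes from exactly
one pair $(x,\eta)$ with $\eta\in C_x$. The differential of the $C^1$ map
$(x,\eta)\mapsto\xi$ is block triangular, and its diagonal blocks are $M$ and the
identity. The area formula now gives (ii).
\end{proof}

The next lemma will be used to integrate over a normal space of any dimension.

\begin{lem}\label{lem:gauss}
If $\alpha(\zeta)=\beta+\langle q,\zeta\rangle$ is an affine function on $\R^m$,
then
\[
\int_{\{\alpha>0\}}(2\pi\alpha)^{-m/2}e^{-|\zeta|^2/(2\alpha)}\,d\zeta\le1 .
\]
\end{lem}

\begin{proof}
This is clear if $q=0$. Otherwise, integrate first over the directions orthogonal
to $q$, and then substitute $\alpha=s^2$. The integral becomes
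\[
\frac{2}{\sqrt{2\pi}\,|q|}\int_0^\infty\exp\Big(-\frac{(s-\beta/s)^2}{2|q|^2}\Big)\,ds .
\]
Replacing $\beta$ by $|\beta|$ does not decrease it. For $\beta\ge0$ it equals $1$,
by the Cauchy--Schl\"omilch formula
$\int_0^\infty F((s-\beta/s)^2)\,ds=\int_0^\infty F(s^2)\,ds$.
\end{proof}

\section{Monotonicity}

Let $\Sigma^k\subset B^n$ be complete, proper and minimal, with induced hyperbolic
gradient $\nabla$ and Laplacian $\triangle$. For $\theta\in\mathbb S^{n-1}$ put
\[
t=\cosh\rho=\frac{1+|x|^2}{1-|x|^2},\qquad \ell_\theta=\frac{|x-\theta|^2}{1-|x|^2}.
\]
Then $2t=\ell_\theta+\ell_{-\theta}$, and $\ell_\theta=1/y$ in a suitable
half-space model. The functions $\ell_\theta$ span the space $\mathcal L$ of linear
coordinate functions of the hyperboloid model. This space contains
$t_p=\cosh\dist(p,\cdot)$ for every $p\in\Hy^n$. The ambient Hessian of
$\ell\in\mathcal L$ is $\ell$ times the metric, so $\triangle\ell=k\ell$ on
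$\Sigma$. We also set
\[
w=\sqrt{t^2-|\nabla t|^2}\ \ge1,\qquad t_0=\min_\Sigma t,\qquad
\Theta=\frac{\rvol(\partial_\infty\Sigma)}{k\omega_k},
\]
and
\[
Z(\lambda)=\int_\Sigma e^{-\lambda t}dV,\qquad
Z_0(\mu)=\int_{\Hy^k}e^{-\mu\cosh\rho}dV=k\omega_k\int_1^\infty e^{-\mu s}(s^2-1)^{(k-2)/2}ds .
\]
The function $Z_0$ is a decreasing diffeomorphism of $(0,\infty)$, and
\begin{equation}\label{eq:asymp}
Z_0(\mu)\sim k\omega_k(k-2)!\,\mu^{1-k}\quad(\mu\to0),\qquad
Z_0(\mu)\sim(2\pi/\mu)^{k/2}e^{-\mu}\quad(\mu\to\infty).
\end{equation}
We begin with a consequence of Anderson's monotonicity formula \cite{Anderson}.

\begin{lem}\label{lem:growth}
We have $Z(\lambda)\le\Theta Z_0(\lambda)$ for all $\lambda>0$. Moreover, $t$ has
regular values $s_j\to\infty$ with $\vol(\{t=s_j\})=O(s_j^{k-1})$.
\end{lem}

\begin{proof}
The level set $\{t=s\}$ is $\Sigma\cap\partial B_R$, where $s=(1+R^2)/(1-R^2)$. If
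$s$ is a regular value, its hyperbolic volume is $(\sqrt{s^2-1}/R)^{k-1}$ times its
Euclidean volume. This gives the second assertion.

Let $\Phi(s)=k\int_{\{t\le s\}}t\,dV$. At regular values,
$\Phi(s)=\int_{\{t=s\}}|\nabla t|\,d\sigma$. Where $t>1$ we have
\[
\Div\big((t^2-1)^{-k/2}\nabla t\big)=kt(t^2-1)^{-k/2-1}(w^2-1)\ge0 ,
\]
so $\Phi(s)(s^2-1)^{-k/2}$ is nondecreasing. Since $|\nabla t|^2\le t^2-1$, it is
bounded by $\rvol(\partial_\infty\Sigma)$. Thus
$\Phi(s)\le\Theta\,k\omega_k(s^2-1)^{k/2}$, and the right side is $\Theta$ times
the function $\Phi$ of $B^k$. The first assertion follows from
\[
Z(\lambda)=\int_1^\infty\Phi(s)\Big(-\frac{d}{ds}\frac{e^{-\lambda s}}{ks}\Big)ds .\qedhere
\]
\end{proof}

In particular $\Theta>0$, all the integrals $\int_\Sigma t^je^{-\lambda t}dV$ are
finite, and $Z$ is smooth. The following inequality is the heart of the argument.

\begin{prop}\label{prop:LS}
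Let $u=\lambda t+\phi$ with $\lambda>0$ and $\phi\in C_c^\infty(\Sigma)$, and define
$\mu$ by $Z_0(\mu)=\int_\Sigma e^{-u}dV$. Then for every $\ell=\ell_\theta$,
\[
\mathcal F_\ell(u):=\int_\Sigma e^{-u}\Big[\ell\,\big(u^2+|\nabla u|^2-\mu^2\big)
-2u\langle\nabla u,\nabla\ell\rangle\Big]dV\ge0 .
\]
\end{prop}

\begin{proof}
We work in the half-space model in which $\ell=1/y$. Let $m=n-k$ and fix
$0<\mu'<\mu$. Define
\[
\psi(\xi)=(2\pi\xi_n)^{-m/2}\,\xi_n^{-k}\exp\Big(-\frac{|\xi|^2+\mu'^2}{2\xi_n}\Big)
\quad\text{if }\xi_n>0,
\]
and $\psi=0$ otherwise. Integrating out $\xi_1,\dots,\xi_m$ leaves the function
$z_k^{-k}\exp(-(|z|^2+\mu'^2)/(2z_k))$ on the upper half of $\R^k$. There
$(|z|^2+\mu'^2)/(2z_k)=\mu'\cosh\dist(z,\mu'e)$. Hence
$\int\psi\,d\xi=Z_0(\mu')>Z_0(\mu)$, and we can fix $R$ such that
\begin{equation}\label{eq:R}
\int_{\{|\xi|<R\}}\psi\,d\xi>\int_\Sigma e^{-u}dV .
\end{equation}

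With $\mu'$ in place of $\mu$, the integrand of $\mathcal F_\ell(u)$ is
$\ell e^{-u}Q$, where
\[
Q=u^2+y^2|Du|^2+2uy\langle Du,e\rangle-\mu'^2 .
\]
Let $\Omega$ be a component of $\{t\le s_j\}$. We claim that
\begin{equation}\label{eq:claim}
\int_\Omega\ell e^{-u}Q\,dV+2R\int_{\partial\Omega}\ell e^{-u}d\sigma\ge0 .
\end{equation}
If not, the left side vanishes when $Q$ is replaced by $Q+c$ for some constant
$c>0$. This is the solvability condition for the linear Neumann problem
\[
2\,\ediv(y^{-k}e^{-u}Dv)=-y^{-k-1}e^{-u}(Q+c)\ \text{ in }\Omega,\qquad
\frac{\partial v}{\partial\bar\nu}=R\ \text{ on }\partial\Omega .
\]
A solution is smooth and satisfies $2Lv=2y\langle Du,Dv\rangle-Q-c$. Therefore, for
$\xi=Dv+\eta$,
\begin{equation}\label{eq:square}
|\xi|^2+\mu'^2-2Lv=|\xi-ue-yDu|^2+2u\xi_n+c\ \ge\ |\eta-ue^\perp|^2+2u\xi_n .
\end{equation}
If $\eta\in C_x$ and $\xi_n>0$, then Lemma \ref{lem:abp}(i) and the
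arithmetic-geometric mean inequality give
\[
y^k\det M\le\Big(\xi_n+\frac{Lv}{k}\Big)^k\le\xi_n^k\,e^{Lv/\xi_n}.
\]
Combining this with \eqref{eq:square}, we obtain
\[
\psi(\xi)\,y^k\det M\le e^{-u}\,(2\pi\xi_n)^{-m/2}\exp\Big(-\frac{|\eta-ue^\perp|^2}{2\xi_n}\Big).
\]
For fixed $x$, the coordinate $\xi_n$ is an affine function of
$\zeta=\eta-ue^\perp\in N_x$. Lemma \ref{lem:gauss} and Lemma \ref{lem:abp}(ii) now
give $\int_{\{|\xi|<R\}}\psi\,d\xi\le\int_\Omega e^{-u}dV$. This contradicts
\eqref{eq:R} and proves \eqref{eq:claim}.

Sum \eqref{eq:claim} over the components and let $j\to\infty$. Since
$|\nabla\ell|\le\ell\le2t$, Lemma \ref{lem:growth} shows that the interior term
converges and that the boundary term is $O(s_j^ke^{-\lambda s_j})$. Finally let
$\mu'\to\mu$.
\end{proof}

Recall that $a(\lambda)$ is defined by $Z(\lambda)=Z_0(\lambda a(\lambda))$. The
functional $\mathcal F_\ell$ is linear in $\ell$, so we may average over $\theta$
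and $-\theta$ to get
\begin{equation}\label{eq:key}
\mathcal F_t(\lambda t)=\lambda^2\int_\Sigma\big(w^2-a(\lambda)^2\big)\,t\,e^{-\lambda t}dV\ge0 .
\end{equation}

\begin{thm}\label{thm:mono}
The function $a(\lambda)$ is nondecreasing on $(0,\infty)$, and
\[
\Theta^{-1/(k-1)}\le a(\lambda)\le t_0=\lim_{\lambda\to\infty}a(\lambda).
\]
It is constant if and only if $\Sigma$ is a cap.
\end{thm}

\begin{proof}
Write $Z_b(\lambda)=Z_0(b\lambda)$ for $b>0$. (No confusion with $Z_0$ will arise.)

\emph{Step 1: large $\lambda$.} Let $p\in\Sigma$ be a minimum point of $t$. The
Hessian $S$ of $t$ at $p$ is nonnegative and has trace $kt_0$, so
$\det S\le t_0^k$. Rescaling normal coordinates at $p$ by $\sqrt\lambda$ and using
Fatou's lemma, we find
\[
\liminf_{\lambda\to\infty}\lambda^{k/2}e^{\lambda t_0}Z(\lambda)
\ge\int_{\R^k}e^{-S(z,z)/2}dz\ge(2\pi/t_0)^{k/2}.
\]
By \eqref{eq:asymp} this says that
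\begin{equation}\label{eq:laplace}
\liminf_{\lambda\to\infty}Z(\lambda)/Z_{t_0}(\lambda)\ge1 .
\end{equation}
Also $Z(\lambda)\le e^{-(\lambda-1)t_0}Z(1)$ for $\lambda\ge1$. These two bounds
and \eqref{eq:asymp} imply $a(\lambda)\to t_0$.

\emph{Step 2: monotonicity.} Let $Y(\lambda)=\int_\Sigma w^2e^{-\lambda t}dV$. The
divergence theorem for $e^{-\lambda t}\nabla t$ gives
$k\int te^{-\lambda t}=\lambda\int|\nabla t|^2e^{-\lambda t}$, and hence
\begin{equation}\label{eq:Y}
Y=Z''+\frac k\lambda Z' .
\end{equation}
On $B^k$ we have $w=1$, so \eqref{eq:Y} also shows that
$Z_b''+\frac k\lambda Z_b'=b^2Z_b$. Inequality \eqref{eq:key} states that
$-Y'\ge a(\lambda)^2(-Z')$.

Fix $\lambda_1>0$ and let $b=\inf_{\lambda\ge\lambda_1}a(\lambda)$, which is
positive by Step 1. Integrating from $\lambda$ to $\infty$ gives $Y\ge b^2Z$ on
$[\lambda_1,\infty)$. On this interval, therefore,
\[
\frac{d}{d\lambda}\Big[\lambda^k\big(Z'Z_b-ZZ_b'\big)\Big]=\lambda^kZ_b\,(Y-b^2Z)\ge0 .
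\]
The expression in brackets tends to $0$ at infinity, so it is nonpositive. Thus
$Z/Z_b$ is nonincreasing on $[\lambda_1,\infty)$. It is at most $1$ there, because
$a(\lambda)\ge b$.

If the infimum $b$ is attained, then $Z/Z_b$ takes the value $1$. If it is not
attained, then $b=t_0$, and $Z/Z_b\to1$ by \eqref{eq:laplace}. In both cases
$Z(\lambda_1)=Z_b(\lambda_1)$, that is, $a(\lambda_1)=b$. Hence $a(\lambda)$ is
nondecreasing, and $a(\lambda)\le t_0$.

\emph{Step 3: small $\lambda$.} Let $0<b<\Theta^{-1/(k-1)}$. By \eqref{eq:asymp},
$Z_b(\lambda)/Z_0(\lambda)\to b^{1-k}>\Theta$ as $\lambda\to0$. Lemma
\ref{lem:growth} then gives $a(\lambda)>b$ for small $\lambda$, and so for all
$\lambda$.

\emph{Step 4: rigidity.} On a cap we have $t=t_0t_p$ by the hyperbolic Pythagorean
theorem, so $a(\lambda)\equiv t_0$. Conversely, suppose that $a(\lambda)$ is a
constant $a$, necessarily $a=t_0$. Then $Y=a^2Z$, and equality holds in
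\eqref{eq:key}. Taking $\lambda=1$ and using Proposition \ref{prop:LS}, we see that
$\mathcal F_\ell(t)=0$ for each $\ell=\ell_\theta$. Hence
$\varepsilon\mapsto\mathcal F_\ell(t+\varepsilon\phi)$ has a minimum at $0$ for all
$\phi\in C_c^\infty(\Sigma)$. We differentiate, integrate by parts and use
$\ell\triangle t=t\triangle\ell$. The result is
\[
\int_\Sigma\phi\,e^{-t}\Big[\ell(a^2-w^2)+2\big(\ell t-\langle\nabla\ell,\nabla t\rangle\big)-c_\ell\Big]dV=0,
\]
where the constant $c_\ell=-2a\int_\Sigma\ell e^{-t}dV/Z_0'(a)$ comes from the
variation of $\mu$. So the bracket vanishes identically. At $p$ we have
$\nabla t=0$ and $w=t=a$, whence $c_\ell=2a\ell(p)$. By linearity,
\begin{equation}\label{eq:EL}
\ell(a^2-w^2)+2\big(\ell t-\langle\nabla\ell,\nabla t\rangle\big)=2a\,\ell(p)
\qquad\text{for all }\ell\in\mathcal L .
\end{equation}

For $\ell=t$ this reads $(t-2)(a^2-w^2)=0$. Since $\triangle t>0$, the set
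$\{t=2\}$ has empty interior, and so $w\equiv a$. For $\ell=t_p$, equation
\eqref{eq:EL} and the reverse Cauchy--Schwarz inequality for timelike vectors give
\[
a=t_pt-\langle\nabla t_p,\nabla t\rangle\ge w\sqrt{t_p^2-|\nabla t_p|^2}\ge a .
\]
Equality throughout forces $t=at_p$ and $|\nabla t_p|^2=t_p^2-1$. The second
identity means that the ambient gradient of $t_p$ is tangent to $\Sigma$.

By properness, the geodesic from any point of $\Sigma$ to $p$ therefore stays in
$\Sigma$, and it arrives tangent to one of the finitely many sheets through $p$.
Thus $\Sigma$ is a union of $N$ totally geodesic $k$-planes through $p$. Since
$t=at_p$, we get $Z=NZ_a$, and so $N=1$.
\end{proof}

\section{Nonlinear isoperimetric inequality}

In the Poincar\'e ball the Euclidean volume form of $\Sigma$ is $(1+t)^{-k}dV$. For
$a>0$ put
\begin{equation}\label{eq:V}
\mathcal V(a)=\int_{\Hy^k}\frac{dV}{(1+a\cosh\rho)^k}=k\omega_k\,a^{1-k}c_k(a),
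\end{equation}
where the second equality is the substitution $s=a\cosh\rho$. A cap with $t_0=a$
has Euclidean volume $\mathcal V(a)$. Its ideal boundary is a round sphere of
radius $1/a$.

\begin{thm}\label{thm:main}
Suppose that $\Sigma^k\subset B^n$ is complete, proper and minimal, and define $a$
by $\rvol(\partial_\infty\Sigma)=k\omega_k\,a^{1-k}$. Then
\begin{equation}\label{eq:main}
\rvol(\Sigma)\le\mathcal V(a)=c_k(a)\,\rvol(\partial_\infty\Sigma),
\end{equation}
and the caps are the only cases of equality.
\end{thm}

\begin{proof}
We have $(k-1)!\,(1+s)^{-k}=\int_0^\infty\lambda^{k-1}e^{-\lambda}e^{-\lambda s}d\lambda$.
By Tonelli's theorem,
\begin{equation}\label{eq:mix}
\rvol(\Sigma)=\frac1{(k-1)!}\int_0^\infty\lambda^{k-1}e^{-\lambda}Z_0\big(\lambda a(\lambda)\big)\,d\lambda ,
\end{equation}
and the same formula with $a$ in place of $a(\lambda)$ gives $\mathcal V(a)$.
Theorem \ref{thm:mono} shows that $a(\lambda)\ge\Theta^{-1/(k-1)}=a$. As $Z_0$ is
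strictly decreasing, \eqref{eq:main} follows. Equality forces
$a(\lambda)\equiv a$, and then $\Sigma$ is a cap. Caps give equality by the
discussion after \eqref{eq:V}.
\end{proof}

Since $c_2(a)=1/(1+a)$, the result takes a simple form for surfaces.

\begin{cor}
If a complete proper minimal surface in $B^n$ has Euclidean area $A$ and ideal
boundary of Euclidean length $L$, then
\[
A\le\frac{L^2}{2\pi+L},
\]
with equality exactly for caps.
\end{cor}

We also obtain an inequality of the form \eqref{eq:classical} which needs no lower
bound on the boundary volume and no assumption on the position of $\Sigma$.

\begin{cor}\label{cor:power}
Every $\Sigma$ as in Theorem \ref{thm:main} satisfies
\[
\rvol(\Sigma)<\frac{\vol(\mathbb S^k)}{2}
\left(\frac{\rvol(\partial_\infty\Sigma)}{\vol(\mathbb S^{k-1})}\right)^{k/(k-1)},
\]
and the constant cannot be lowered.
\end{cor}

\begin{proof}
By \eqref{eq:V}, $a^k\mathcal V(a)$ increases strictly to
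$\int_{\Hy^k}\cosh^{-k}\rho\,dV=\frac12\vol(\mathbb S^k)$ as $a\to\infty$. Apply
Theorem \ref{thm:main}. Caps with $a\to\infty$ show that the constant is optimal.
\end{proof}

\begin{rem}
Inserting Lemma \ref{lem:growth} into \eqref{eq:mix} recovers \eqref{eq:MS}. Thus
\eqref{eq:main} remains true with $c_k(\max\{a,1\})$ in place of $c_k(a)$, and in
this form it contains the inequality of Min and Seo. For $a<1$ we do not improve on
\eqref{eq:MS}. Unions of flat balls through $O$ attain it whenever $\Theta$ is an
integer, and the optimal bound for other $\Theta>1$ is not determined here.
\end{rem}

\begin{rem}
The bound $a(\lambda)\le t_0$ gives $\rvol(\Sigma)\ge\mathcal V(t_0)$ and
$\rvol(\partial_\infty\Sigma)\ge k\omega_kt_0^{1-k}$. For $t_0=1$ these are in
\cite{MS}. In general they can also be derived from the prescribed point estimate
of Naff and Zhu \cite{NZ1}, the hyperbolic counterpart of \cite{BH}, and we do not
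claim them as new.
\end{rem}

\section{Isoperimetric inequality for the hyperbolic volume}

We return to the notation of Section 2. Two lemmas are needed. The first provides
the function to which Lemma \ref{lem:abp} will be applied.

\begin{lem}\label{lem:pde}
There exist $\kappa\in\R$ and $v\in C^2(\Omega)$ such that
\begin{equation}\label{eq:pde}
y^k\ediv(y^{1-k}Dv)=k\kappa-|H|+\max\{\langle Dv,e\rangle,-1\}\ \text{ in }\Omega,
\qquad\frac{\partial v}{\partial\bar\nu}=1\ \text{ on }\partial\Omega .
\end{equation}
\end{lem}

\begin{proof}
Denote the left side by $Pv$, and fix $p>k$. For $f\in C^1(\Omega)$, let
$Tf\in W^{2,p}$ be the solution with mean zero of
\[
Pv=c(f)-|H|+\max\{\langle Df,e\rangle,-1\},\qquad\partial v/\partial\bar\nu=1 .
\]
The constant $c(f)$ is determined by the solvability condition. Both $|c(f)|$ and
$\|Tf\|_{W^{2,p}}$ are bounded by $C(1+\|f\|_{C^1})$, and $T$ is a continuous
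compact map of $C^1(\Omega)$ to itself. By the Leray--Schauder theorem
\cite[Theorem 11.3]{GT}, $T$ has a fixed point provided that the solutions of
$v=\tau Tv$, $0\le\tau\le1$, are bounded in $C^1$.

Suppose that there are such solutions with $\|v_j\|_{C^1}\to\infty$. A subsequence
of $v_j/\|v_j\|_{C^1}$ converges in $C^1$, and weakly in $W^{2,p}$, to a function
$f$ with mean zero and $\|f\|_{C^1}=1$. For some constants $\tau$ and $c$,
\[
Pf-\tau\max\{\langle Df,e\rangle,0\}=c,\qquad\partial f/\partial\bar\nu=0 .
\]
Schauder theory gives $f\in C^2$. We may regard this as a linear equation for $f$
with bounded coefficients, no zeroth order term, and a right side of one sign. By
the strong maximum principle and the Hopf lemma, $f$ is constant. Hence $f=0$, a
contradiction.

A fixed point solves \eqref{eq:pde}. The right side is then H\"older continuous, so
the solution is $C^2$.
\end{proof}

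\begin{lem}\label{lem:convex}
Let $K\subset\R^3$ be convex, and let $G(s)$ be the volume of
$\{|\zeta|^2<s\}\setminus K$. Then $G''\ge\frac14G'\ge0$ on $(-\infty,1)$ in the
sense of distributions.
\end{lem}

\begin{proof}
If $K$ is empty, then $G=\frac{4\pi}3s_+^{3/2}$ and the claim is clear. Otherwise
we may assume that $K$ is closed. Let $\zeta_0$ be its point nearest to $0$, and
let $r_0=|\zeta_0|$. The set $\{\langle\zeta-\zeta_0,\zeta_0\rangle<0\}$ is
disjoint from $K$. If $r_0=0$ it is empty. If $r_0>0$ it is a half-space, and its
contribution to $G$ has derivative $\pi(\sqrt s+\min\{\sqrt s,r_0\})$ for $s>0$.
For $0<s<1$ this is at most $2\pi$ and grows at a rate of at least $\pi/2$, as
required.

On the rest of $\R^3$ we use polar coordinates about $\zeta_0$. Consider a unit
vector $\omega$ with $c=\langle\omega,\zeta_0\rangle\ge0$. The ray in this
direction leaves $K$ at some distance $\tau_K\in[0,\infty]$. It misses the ball if
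$s\le r_0^2$. Otherwise it leaves the ball at distance $q-c$, where
$q=\sqrt{s-r_0^2+c^2}\le\sqrt s$. Its contribution to $G$ is then
$\frac13((q-c)^3-\tau_K^3)_+$. The derivative of this in $s$ vanishes up to a
threshold, and afterwards equals $\frac q2(1-c/q)^2$. The logarithmic derivative of
the last expression is at least $1/(2q^2)\ge1/2$. So each ray satisfies the claimed
inequalities, and we integrate over $\omega$.
\end{proof}

A geodesic ball of radius $r$ and volume $V$ in $\Hy^k$ has $I'(V)=(k-1)\coth r$.
Hence $I$ is strictly concave, and it is strictly subadditive because $I(0)=0$.

\begin{thm}\label{thm:hyp}
If $\Omega^k\subset\Hy^n$ is compact, with smooth and possibly empty boundary, and
$n\le k+4$, then
\[
\vol(\partial\Omega)+\int_\Omega|H|\,dV\ge I(\vol(\Omega)),
\]
with equality precisely for geodesic balls in totally geodesic $k$-planes.
\end{thm}

\begin{proof}
By strict subadditivity we may assume that $\Omega$ is connected. By a totally
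geodesic inclusion we may assume that $n=k+4$. Take $\kappa$ and $v$ from Lemma
\ref{lem:pde}, and write $b=\langle Dv,e\rangle$. Integrating \eqref{eq:pde}
against $dV$ gives
\begin{equation}\label{eq:flux}
\vol(\partial\Omega)+\int_\Omega|H|\,dV=(k\kappa-1)\vol(\Omega)+\int_\Omega(1+b)_+\,dV .
\end{equation}
The left side of \eqref{eq:pde} is $Lv+b$. Hence $Lv=k\kappa-|H|$ wherever
$|Dv|<1$, and Lemma \ref{lem:abp}(i) yields
\begin{equation}\label{eq:trace}
0\le y\,\tr M\le k(\kappa+\xi_n)\qquad\text{if }\eta\in C_x\text{ and }|\xi|<1 .
\end{equation}
Every $\xi$ in the open unit ball occurs here, so $\kappa\ge1$. For $|\xi|<1$
define
\[
g(x,\eta)=\frac{y^k\det M}{(\kappa+\xi_n)^k}\ \text{ if }\eta\in C_x,\qquad
g(x,\eta)=0\ \text{ otherwise}.
\]
By \eqref{eq:trace}, $0\le g\le1$.

Let $\varphi$ be either of the functions $\varphi(r)=1$ and $\varphi(r)=1+r$. For
$s<1$ put
\[
E(s)=\int_\Omega\int_{\{\eta\in N_x:\,|\xi|^2<s\}}\varphi(\xi_n)\,(1-g)\,d\eta\,dV .
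\]
We first show that
\begin{equation}\label{eq:E}
E''\ge\tfrac14E'\ge0\quad\text{on }(-\infty,1).
\end{equation}
Fix $x$, and slice the four-dimensional space $N_x$ by parallel hyperplanes
orthogonal to $e^\perp$ (any parallel family will do if $e^\perp=0$). On a slice,
$\xi_n$ is constant. Also $|\xi|^2=s_0+|\zeta|^2$, where $s_0\ge0$ is constant and
$\zeta\in\R^3$ is a Euclidean coordinate. The set $C_x$ is convex, $M$ is affine in
$\eta$, and $\det^{1/k}$ is concave on nonnegative matrices. So for $0<\gamma<1$
the set $K_\gamma=\{\zeta:|\xi|<1,\ g>\gamma\}$ is convex. On $\{|\xi|<1\}$ we have
$1-g=\int_0^1\mathbf 1_{\R^3\setminus K_\gamma}d\gamma$ and $\varphi(\xi_n)\ge0$.
Thus $E$ is a superposition, with nonnegative weights, of functions $G(s-s_0)$ as
in Lemma \ref{lem:convex}. This proves \eqref{eq:E}.

Next we compute $E$. A ball of radius $\sqrt s$ in $\R^4$ has volume $\pi^2s^2/2$.
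The mean of $\varphi(\xi_n)$ over a ball centered at the origin of $N_x$ is
$\varphi(b)$. Apply Lemma \ref{lem:abp}(ii) to
$\psi=\varphi(\xi_n)(\kappa+\xi_n)^{-k}\mathbf 1_{\{|\xi|^2<s\}}$, and integrate
out $\xi_1,\dots,\xi_4$. We obtain
\[
\frac{2}{\pi^2}E(s)=\int_\Omega(s-|Dv|^2)_+^2\,\varphi(b)\,dV
-\int_{\R^k}(s-|z|^2)_+^2\,\frac{\varphi(z_k)}{(\kappa+z_k)^k}\,dz .
\]
Differentiating twice, using \eqref{eq:E} and letting $s\to1$, we find
\begin{equation}\label{eq:moment}
\int_{\{|Dv|<1\}}\varphi(b)\,dV-\int_{B^k}\frac{\varphi(z_k)}{(\kappa+z_k)^k}\,dz
\ \ge\ \frac1{4\pi^2}\,\sup_{s<1}E'(s)\ \ge\ 0 .
\end{equation}

The integral $V_\kappa=\int_{B^k}(\kappa+z_k)^{-k}dz$ is the hyperbolic volume of
the Euclidean unit ball centered at height $\kappa$ in the half-space $\Hy^k$.
Taking $\varphi=1$ in \eqref{eq:moment} gives $V_\kappa\le\vol(\Omega)$. A horoball
has infinite volume, so $\kappa>1$. The ball is therefore a geodesic ball whose
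radius $r$ satisfies $\coth r=\kappa$, and $I'(V_\kappa)=(k-1)\kappa$. The
divergence theorem for $(\kappa+z_k)^{1-k}z$ gives
\[
I(V_\kappa)=\int_{\mathbb S^{k-1}}(\kappa+z_k)^{1-k}
=(k\kappa-1)V_\kappa+\int_{B^k}\frac{1+z_k}{(\kappa+z_k)^k}\,dz .
\]
We now combine \eqref{eq:flux}, inequality \eqref{eq:moment} for $\varphi(r)=1+r$,
and the concavity of $I$:
\begin{align*}
\vol(\partial\Omega)+\int_\Omega|H|\,dV
&\ge I(V_\kappa)+(k\kappa-1)\big(\vol(\Omega)-V_\kappa\big)\\
&\ge I(\vol(\Omega))+(\kappa-1)\big(\vol(\Omega)-V_\kappa\big)\ \ge\ I(\vol(\Omega)).
\end{align*}

Suppose that equality holds. Then $\vol(\Omega)=V_\kappa$. By \eqref{eq:moment}
with $\varphi=1$, the set $\{|Dv|<1\}$ has full measure and $E\equiv0$. Thus $g=1$
almost everywhere on $\{|\xi|<1\}$. By \eqref{eq:trace}, the equality case of the
arithmetic-geometric mean inequality, and continuity,
\[
D^2v-\langle\bar A,\eta\rangle=y^{-1}\big(\kappa+b+\langle\eta,e\rangle\big)\,\mathrm{Id}
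\qquad\text{whenever }|\xi|<1 .
\]
Comparing the terms linear in $\eta$ with \eqref{eq:A} shows that $A=0$ on a dense
set. So $\Omega$ is totally geodesic.

The half-space model was arbitrary, so we may repeat the argument in one in which
$\Omega$ lies in a vertical $k$-plane. Then $D^2v=h\,\mathrm{Id}$ on a flat
manifold, where $h=(\kappa+b)/y>0$. Since $k\ge2$, the function $h$ is constant,
and $Dv=h(x-x_0)$ for some point $x_0$. We have $|Dv|\le1$ on $\Omega$, with
equality on $\partial\Omega$ by the boundary condition. Hence $\Omega$ is immersed
in the $k$-ball $\{|x-x_0|\le1/h\}$, with boundary going to boundary. Such an
immersion is a covering, and therefore a diffeomorphism. So $\Omega$ is a geodesic
ball. The converse is the definition of $I$.
\end{proof}

For $k=2$ one has $I(V)^2=4\pi V+V^2$. This removes the hypothesis of radial
connectedness from the theorem of Choe and Gulliver when $n\le6$.

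\begin{cor}
Every compact minimal surface in $\Hy^n$, $n\le6$, satisfies \eqref{eq:CG}.
Equality characterizes geodesic disks in totally geodesic planes.
\end{cor}

\begin{rem}
Theorem \ref{thm:main} has no restriction on the codimension, but we do not know
whether Theorem \ref{thm:hyp} holds for $n>k+4$. By rescaling, that would imply the
Euclidean conjecture \eqref{eq:classical} in the same codimension.
\end{rem}

\end{document}
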